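\documentclass[11pt,a4paper,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{{\rm area}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\length}{{\rm length}}
\newcommand{\FV}{{\rm FillVol}}
\newcommand{\Fill}{{\rm Fill}_{\eta}}
\newcommand{\CAT}{{\rm CAT}}
\newcommand{\cf}{{\it cf.}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Filling inequalities for surfaces in rank two]{Filling inequalities for surfaces\\ in CAT(0) spaces of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
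We show that, in a complete $\CAT(0)$ space of asymptotic rank at most two, every Lipschitz two-sphere bounds a ball whose volume is controlled linearly by its area. This proves Gromov's isoperimetric gap conjecture for two-spheres, with no assumption on the dimension of the space. For surfaces of genus~$g$, the bound is multiplied by $\log(g+2)$, and every Lipschitz two-cycle of area~$A$ has filling volume $O(A\log(A+2))$. Both logarithms are necessary. In particular, the conjecture fails for arbitrary cycles if no group action is assumed.\\

\noindent {\scshape R\'esum\'e.}
Dans un espace $\CAT(0)$ complet de rang asymptotique au plus deux, toute sph\`ere lipschitzienne de dimension deux borde une boule de volume au plus proportionnel \`a son aire. Ceci \'etablit une conjecture de Gromov dans le cas des sph\`eres. En genre~$g$, la borne est multipli\'ee par $\log(g+2)$, et ce facteur est optimal.
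\end{abstract}

\maketitle

\section{Introduction}

The isoperimetric behaviour of a nonpositively curved space is governed by its flat subspaces. This is best understood for curves. In a $\CAT(0)$ space, a loop of length~$\ell$ spans a disk of area at most $\ell^2/4\pi$. If the space is proper, cocompact and contains no flat plane, then it is hyperbolic and this quadratic bound drops to a linear one, \cf~\cite[III.H]{BH}.

In higher dimension, the $k$-cycles of a complete $\CAT(0)$ space~$X$ satisfy the Euclidean inequality
\begin{equation} \label{eq:eucl}
\FV(z) \leq C \, \vol(z)^{\frac{k+1}{k}},
\end{equation}
\cf~\cite{Gr83}, \cite{We05}. M.~Gromov~\cite[\S6.B$_2$]{Gr93} conjectured that
\begin{equation} \label{eq:lin}
\FV(z) \leq C \, \vol(z)
\end{equation}
whenever $X$ is proper, cocompact and contains no flat of dimension~$k+1$. Without a group action, the maximal dimension of a flat is replaced with the asymptotic rank, \cf~Definition~\ref{def:rank}. The assertion that \eqref{eq:lin} holds as soon as $k$ reaches the asymptotic rank is known as the \emph{isoperimetric gap conjecture}, \cf~\cite{DLPS}, \cite{LSU}.

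The inequality~\eqref{eq:lin} is known for hyperbolic groups~\cite{La}, for symmetric spaces~\cite{Le} and for cycles of controlled density~\cite{GL}. In general, S.~Wenger~\cite{We11} proved that the constant in~\eqref{eq:eucl} tends to zero for large cycles of dimension at least the asymptotic rank.

The first case beyond hyperbolicity, that of surfaces in rank two, has received special attention. P.~Papasoglu~\cite{Pa} related it to the Cheeger constant of surfaces. Then C.~Dru\c{t}u, U.~Lang, P.~Papasoglu and S.~Stadler~\cite{DLPS} showed that the Lipschitz two-spheres of a proper $\CAT(0)$ space of asymptotic rank at most two satisfy
\begin{equation} \label{eq:dlps}
\FV(f) \leq C_\delta \, \area(f)^{1+\delta}
\end{equation}
for every $\delta>0$. They obtained a similar bound for surfaces of a given genus. U.~Lang, S.~Stadler and D.~Urech~\cite{LSU} extended~\eqref{eq:dlps} to arbitrary cycles when $X$ has finite asymptotic Nagata dimension. To our knowledge, J.~Peteranderl~\cite{Pe} has since announced~\eqref{eq:lin} in every rank under the same assumption (we have not checked this preprint and do not use it). That assumption is not known to hold for all cocompact $\CAT(0)$ spaces. \\

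In this article, we remove the exponent~$\delta$ from~\eqref{eq:dlps} without any assumption on the dimension, and we determine how the constant depends on the genus.

\begin{theorem} \label{theo:A}
Let $X$ be a complete $\CAT(0)$ space of asymptotic rank at most two. There exists a constant $C=C(X)$ such that every Lipschitz map $f:\Sigma \to X$ from a closed oriented surface of genus~$g\geq 0$ satisfies
\begin{equation} \label{eq:A}
\FV(f) \leq C \, \area(f) \, \log \big( 2+ \min\{g,\area(f)\} \big).
\end{equation}
When $\Sigma$ is the two-sphere, the fillings can be chosen to be Lipschitz balls.
\end{theorem}

The surface may be disconnected, in which case $g$ is the largest genus of a component. Every integral Lipschitz two-cycle is carried by such a surface with the same area. Thus, every such cycle of area~$A$ has filling volume at most $C A\log(2+A)$.

A proper cocompact $\CAT(0)$ space with no three-dimensional flat has asymptotic rank at most two, \cf~\cite[Theorem~C]{Kl}. Hence the following dichotomy.

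\begin{corollary} \label{cor:A}
Let $X$ be a proper cocompact $\CAT(0)$ space. Either $X$ contains an isometric copy of~$\R^3$, or the Lipschitz two-spheres of~$X$ satisfy a linear isoperimetric inequality for fillings by balls.
\end{corollary}

The logarithm in~\eqref{eq:A} cannot be improved.

\begin{theorem} \label{theo:B}
There exist a proper $\CAT(0)$ space~$X$ of asymptotic rank two, a constant $c>0$ and Lipschitz embeddings $f_j:\Sigma_j \to X$ of closed surfaces of genus $g_j \to \infty$ such that $\area(f_j)=4\pi(g_j-1)$ and
$$
\FV(f_j) \geq c \, \area(f_j) \, \log g_j.
$$
\end{theorem}

So the gap conjecture is true for two-spheres and, in its asymptotic rank formulation, false for arbitrary two-cycles. The space of Theorem~\ref{theo:B} is not cocompact. We do not decide whether the logarithm can be removed for cocompact spaces, and we do not treat ranks larger than two. \\

The proof adapts the scheme that F.~Balacheff and S.~Sabourau~\cite{BS} devised for their diastolic inequality. They pass to a simplicial surface, cut it along a short multi-loop provided by a bound on Cheeger's constant, cap off the two sides and argue by induction on the number of triangles. Here the caps have to be mapped into~$X$, as in~\cite{Pa} and~\cite{DLPS}. The difficulty is that a loop of length~$\sqrt{A}$ may require a cap of area comparable to~$A$, so that nothing is gained. We overcome it by pushing the surface towards a base point before capping.

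In Section~\ref{sec:rank}, we show that such a push makes triangles thin. This is the only place where the rank is used. Section~\ref{sec:simp} reduces the problem to simplicial surfaces. In Section~\ref{sec:cut}, we iterate the cut of~\cite{BS} to divide a surface into small domains with short boundaries. Applied to disks, this division shows in Section~\ref{sec:loops} that a loop spans a disk of linear area once it has been pushed far enough. The induction is carried out in Section~\ref{sec:proof}: we push the outermost part of the surface, cut it, and replace its pieces with caps of half their total area. Theorem~\ref{theo:B} is proved in Section~\ref{sec:opt}.

\section{Asymptotic rank and definition of the filling volume} \label{sec:rank}

Throughout, $X$ is a complete $\CAT(0)$ space. We refer to~\cite{BH} for the basic facts, in particular for the convexity of the distance.

The volume of a Lipschitz map from a $k$-manifold or a $k$-simplex to~$X$ is the $k$-dimensional Hausdorff measure of its image, counted with multiplicity. The volume of a Lipschitz singular chain $\sum a_i \sigma_i$, with $a_i \in \Z$, is $\sum |a_i| \, \vol(\sigma_i)$. Given a Lipschitz map $f:\Sigma \to X$, the \emph{filling volume}~$\FV(f)$ is the infimal volume of a Lipschitz $3$-chain bounded by the image of a fundamental cycle of~$\Sigma$. For the two-sphere, we also consider the infimal volume of a Lipschitz extension of~$f$ to the ball.

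\begin{definition}[\cf~\cite{We11}] \label{def:rank}
The space $X$ has \emph{asymptotic rank at most two} if there are no subsets $Y_n \subset X$ and reals $s_n \to \infty$ such that the rescaled sets $s_n^{-1} Y_n$ converge to the unit ball of~$\R^3$ in the Gromov--Hausdorff topology.
\end{definition}

From now on, except in Section~\ref{sec:opt}, we assume that this condition holds.

\begin{lemma} \label{lem:tree}
If a closed convex subset of an asymptotic cone of~$X$ is isometric to $Y \times \R$, then $Y$ is an $\R$-tree.
\end{lemma}

\begin{proof}
Otherwise, the $\CAT(0)$ space~$Y$ has geometric dimension at least two. By \cite[Theorem~A]{Kl}, suitable rescalings of subsets of~$Y$ then converge to the unit disk of~$\R^2$. Hence rescalings of finite subsets of $Y \times \R$ converge to the unit ball of~$\R^3$. Every finite subset of an asymptotic cone is approximated by rescaled subsets of~$X$ at arbitrarily large scales. This contradicts Definition~\ref{def:rank}.
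\end{proof}

Fix a base point $p \in X$. For $r \geq 0$, let $\pi_r$ be the nearest point projection onto the closed ball~$B(p,r)$. It is $1$-Lipschitz. For $r \leq r'$, we have $\pi_r \circ \pi_{r'} = \pi_r$ and $d(\pi_r x,\pi_{r'}x) \leq r'-r$. A set is said to lie \emph{above level~$r$} if all its points are at distance at least~$r$ from~$p$.

\begin{proposition} \label{prop:thin}
For every $\delta>0$, there exist $s_0$ and $\kappa$ with the following property. Let $s \geq s_0$ and $r \geq 0$. Let $x_0,x_1,x_2$ be points above level $r+\kappa s$ with mutual distances at most~$s$. Set $y_i=\pi_r x_i$ and
$$
t=\tfrac{1}{2} \big( d(y_0,y_1)+d(y_0,y_2)-d(y_1,y_2) \big).
$$
Then, for every $u \leq t$, the points of the segments $[y_0,y_1]$ and $[y_0,y_2]$ at distance~$u$ from~$y_0$ are at most $\delta s$ apart.
\end{proposition}

\begin{proof}
By convexity, it is enough to treat $u=t$. Suppose there is a sequence of counterexamples with $s \to \infty$ and $\kappa \to \infty$. We omit the index of the sequence.

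Let $c_i(v)=\pi_v x_i$ for $0 \leq v \leq r+\kappa s$. The function $v \mapsto d(c_i(v),c_j(v))$ is convex, vanishes at~$0$ and is at most~$s$. So its slope lies between $0$ and $2/\kappa$ on $[0,r+\kappa s/2]$. In particular, $d(y_i,y_j) \leq 2r/\kappa$. As the triangle $y_0y_1y_2$ has diameter at least~$\delta s$, it follows that $r/s \to \infty$.

Consider the asymptotic cone with base points~$y_0$ and scales~$s$. The geodesics $v \mapsto c_i(r+sv)$ converge to three complete lines~$\bar c_i$, and the distances $d(\bar c_i(v),\bar c_j(v))$ do not depend on~$v$. The union of the lines parallel to~$\bar c_0$ is closed, convex and splits as $Y \times \R$, \cf~\cite[II.2.14]{BH}. Write $\bar c_i(v)=(q_i,v+h_i)$. Comparing distances to~$p$, we get $d(\bar c_i(v),\bar c_j(0)) \geq |v|$, that is,
$$
d(q_i,q_j)^2+(v+h_i-h_j)^2 \geq v^2 \quad \text{ for every } v \in \R.
$$
Therefore $h_0=h_1=h_2$. The limit of the triangles $y_0y_1y_2$ thus lies in $Y \times \{h_0\}$, and it is a tripod by Lemma~\ref{lem:tree}. The two points of the statement converge to the center of this tripod, although their rescaled distance exceeds~$\delta$. This is absurd.
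\end{proof}

\section{From Lipschitz maps to simplicial surfaces} \label{sec:simp}

A \emph{triangulated surface}~$S$ is obtained from finitely many oriented triangles by gluing some of their sides in pairs, compatibly with the orientations. It need not be connected, and two triangles may have several faces in common. It has \emph{genus at most~$g$} if all its components do.

Let $W$ be a set of triangles of~$S$. Denote by~$\partial W$ the set of those sides of triangles of~$W$ which are not glued to a triangle of~$W$. Gluing the triangles of~$W$ along their other sides yields a surface which, slightly shrunk, is a subsurface of~$S$. Its boundary circles are made of the elements of~$\partial W$. We call them the \emph{boundary loops} of~$W$.

To \emph{replace $W$ with disks} is to remove~$W$ and to glue in its place, along the same sides, one triangulated disk for each boundary loop. Topologically, a subsurface is deleted and its boundary circles are capped. This operation preserves~$\partial S$ and does not raise the genus. If $S$ is a disk, the component of the new surface containing~$\partial S$ is a disk.

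\begin{definition}
Let $0<\eta \leq 1$. An \emph{$\eta$-surface} is a triangulated surface with a map from its vertices to~$X$ which takes the endpoints of every edge to points at most $\eta$ apart. We define $\eta$-disks, $\eta$-loops and $\eta$-paths likewise. For a set~$W$ of triangles and a set~$E$ of edges or sides, we put
$$
\area(W)=\eta^2 \, |W| \quad \text{ and } \quad \length(E)=\eta \, |E|.
$$
Diameters and positions in~$X$ always refer to the images of the vertices.
\end{definition}

A $1$-Lipschitz map takes an $\eta$-surface to an $\eta$-surface of the same area.

We use integral chains of oriented simplices $[x_0,\dots,x_k]$ with vertices in~$X$, a simplex with a repeated vertex being zero. An $\eta$-surface~$S$ defines a $2$-chain~$[S]$, which is a cycle if $S$ is closed. For a $2$-cycle~$z$, let
$$
\Fill(z)=\inf \, \eta^3 \, \|c\|_1,
$$
where $c$ runs over the $3$-chains with $\partial c=z$ whose simplices have diameter at most~$2\eta$. This quantity is subadditive.

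\begin{lemma} \label{lem:prism}
Let $z$ be a $2$-cycle which is a sum of $N$ triangles of diameter at most~$\eta$. Let $a(t)$ be $\eta^2$ times the number of these triangles having a vertex at distance greater than~$t$ from~$p$. Then
\begin{equation} \label{eq:push}
\Fill(z-\pi_r z) \leq 3\eta \sum_{j \geq 0} a(r+j\eta).
\end{equation}
If the triangles lie in a ball of radius~$R$, with any center, then
\begin{equation} \label{eq:cone}
\Fill(z) \leq 3(R+\eta) \, \eta^2 N.
\end{equation}
\end{lemma}

\begin{proof}
Order the vertices. The prism operator between $\pi_t$ and $\pi_{t+\eta}$ assigns to each triangle three tetrahedra of diameter at most~$2\eta$. They vanish if the triangle lies in~$B(p,t)$. Summing over $t=r+j\eta$ gives~\eqref{eq:push}. For~\eqref{eq:cone}, take the center of the ball as base point and $r=0$.
\end{proof}

\begin{lemma} \label{lem:disk}
Let $\gamma$ be an $\eta$-loop of length~$\ell$ lying in a ball of radius~$R$. Then $\gamma$ spans an $\eta$-disk of area at most $4(R+\eta)\ell$, and an $\eta$-disk of area at most~$4\ell^2$. Any $\eta$-disk spanned by~$\gamma$ can be moved into this ball without changing its boundary or its area.
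\end{lemma}

\begin{proof}
Join the center to the vertices of~$\gamma$ by segments, and divide each of them into $\lfloor R/\eta \rfloor+1$ equal parts. By convexity, the resulting triangles and quadrilaterals have sides of length at most~$\eta$. The midpoint of a diagonal of such a quadrilateral is within~$\eta$ of its four vertices, and we cone the quadrilateral off from this point. This gives the first bound. The second one follows by taking a vertex of~$\gamma$ as center and $R=\ell-\eta$. For the last assertion, project onto the ball.
\end{proof}

\begin{proposition} \label{prop:approx}
There is a universal constant~$K$ such that, for every Lipschitz map $f:\Sigma \to X$ and every $\eps>0$, there exist $\eta \leq 1$ and an $\eta$-surface~$S$ homeomorphic to~$\Sigma$ with
$$
\area(S) \leq K(\area(f)+\eps) \quad \text{ and } \quad \FV(f) \leq K \, \Fill[S]+\eps.
$$
If $\Sigma$ is a two-sphere, the second inequality holds for fillings by balls.
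\end{proposition}

\begin{proof}
We will use twice that the geodesic homotopy between two $\lambda$-Lipschitz maps at distance at most~$\mu$ has volume $O(\lambda^2\mu)$ per unit area of their domain.

Make $\Sigma$ a simplicial surface formed of unit equilateral triangles, and divide each of them into $q^2$ equal triangles. To such a small triangle~$\Delta$, associate the Euclidean triangle~$\Delta'$ whose squared side lengths are $d(f(x),f(y))^2+q^{-4}$, where $xy$ runs over the sides of~$\Delta$. The Gram matrix of~$\Delta'$ is that of the comparison triangle of the three image points, plus that of an equilateral triangle. So $\Delta'$ is nondegenerate and maps onto the comparison triangle by a $1$-Lipschitz affine map. By the $\CAT(0)$ inequality and Kirszbraun's theorem for $\CAT(0)$ targets~\cite{LS}, the natural map from the boundary of the comparison triangle to~$X$ has a $1$-Lipschitz extension to its interior.

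The triangles~$\Delta'$ form a piecewise flat surface~$\Sigma_q$, with a $1$-Lipschitz map $f_q:\Sigma_q \to X$. Viewed on~$\Sigma$, the maps~$f_q$ are uniformly Lipschitz and at distance $O(1/q)$ from~$f$. Hence they are homotopic to~$f$ with volume $O(1/q)$. By~\cite{Ki}, the map~$f$ is metrically differentiable almost everywhere, and its area is the integral of the Jacobian of its metric differential. This differential is a Euclidean seminorm, since the quadrilateral inequality of~$X$ forces the parallelogram law. By dominated convergence, $\area(\Sigma_q) \to \area(f)$. We fix $q$ large.

Now cut every~$\Delta'$ by a square grid of mesh~$\eta/2$, and mark on each side of~$\Delta'$ the vertices coming from the adjacent triangle. Cone off each cell from an interior point. This yields a simplicial triangulation~$S$ of~$\Sigma_q$, with at most $16 \, \area(\Sigma_q)/\eta^2+O(1/\eta)$ triangles, of diameter at most~$\eta$. With the map~$f_q$, it is an $\eta$-surface. The area bound holds for $\eta$ small.

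Let $c$ be a $3$-chain realizing $\Fill[S]$. Let $V \subset X$ be the finite set formed by the vertices of~$c$ and the images of those of~$S$. Let $P$ be the simplicial complex consisting of the full two-skeleton on~$V$ and of the tetrahedra of~$c$. Order~$V$ and define a Lipschitz map $\iota:P \to X$ by iterated geodesic coning. Each tetrahedron is mapped with volume at most a universal constant times~$\eta^3$.

The vertex map extends to a simplicial map $h:S \to P$. On each triangle of~$S$, parametrized by the standard simplex, $f_q$ and $\iota \circ h$ are $O(\eta)$-Lipschitz and at distance $O(\eta)$. They are therefore homotopic with total volume $O(\eta)$. Since $h_*[S]=\partial c$ and the two-skeleton of~$P$ carries no volume, we obtain the bound on~$\FV(f)$.

Finally, let $S$ be a sphere and $c=\sum a_i \tau_i$. The two-skeleton of~$P$ is simply connected. By the Hurewicz theorem, $h$ is homotopic in this two-skeleton to the sum of the spheres $a_i \, \partial \tau_i$. Thus $h$ has a piecewise linear extension to the ball which maps $\sum |a_i|$ disjoint balls homeomorphically to the corresponding tetrahedra, and the rest to the two-skeleton. Composing with~$\iota$ gives a ball with the required volume. (This last argument is classical, compare~\cite{Wh}.)
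\end{proof}

\section{Cutting simplicial surfaces into small domains} \label{sec:cut}

Our starting point is the simplicial bound on Cheeger's constant of~\cite{BS}.

\begin{proposition}[{\cite[Proposition~5.1]{BS}}] \label{prop:BS}
There is a universal constant $c_0 \geq 1$ with the following property. The $N \geq 2$ triangles of a closed triangulated surface of genus at most~$g$ can be split into two nonempty sets, of cardinalities $N_1 \leq N_2$, which are separated by at most $c_0 \sqrt{g+1} \, N_1/\sqrt{N}$ edges.
\end{proposition}

This is trivial for disconnected surfaces. For the general gluings allowed here, it also follows from the separator theorem of~\cite{GHT} applied to the dual graph, which has degree at most three.

We iterate this cut, coning off both sides at each step as in~\cite{BS}. Divisions of this kind go back to~\cite{LT} for planar graphs. Set $C_0=100 \, c_0$.

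\begin{proposition} \label{prop:div}
Let $W$ be a set of triangles in an $\eta$-surface of genus at most~$g$, and let $b \geq C_0^2(g+1)$. Then $W$ has a partition into sets~$W_i$ of area at most~$b$ such that
$$
\sum_i \length(\partial W_i) \leq \length(\partial W)+C_0 \sqrt{\frac{g+1}{b}} \, \area(W).
$$
\end{proposition}

\begin{proof}
Put $m=b/\eta^2$ and $\lambda=c_0\sqrt{g+1}$, so that $\sqrt{m} \geq 100\lambda$. Define
$$
\varphi(N)=6\lambda \, \max \Big\{ 0, \, \frac{2N}{\sqrt{m}}-\sqrt{N} \Big\}.
$$
This function is nondecreasing and $\frac{1}{2}$-Lipschitz, and it vanishes exactly for $N \leq m/4$.

We claim that the $N$ triangles of a closed surface of genus at most~$g$ can be divided into sets of at most $m$ triangles, with at most $\varphi(N)$ edges between distinct sets. This is clear for $N \leq m$. For $N>m$, apply Proposition~\ref{prop:BS}, and let $e \leq \lambda N_1/\sqrt{N}<N_1$ be the number of separating edges. Coning off the boundary loops of the two sides produces closed surfaces of genus at most~$g$, with $N_1+e<N$ and $N_2+e<N$ triangles. By induction on~$N$, we get a division with at most
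$$
e+\varphi(N_1+e)+\varphi(N_2+e) \leq 2e+\varphi(N_1)+\varphi(N_2)
$$
separating edges. Note that $N_2>m/4$ and $\sqrt{N}-\sqrt{N_2} \leq N_1/\sqrt{N}$. If $N_1 \leq m/4$, then
$$
\varphi(N)-\varphi(N_1)-\varphi(N_2) \geq 6\lambda \Big( \frac{2N_1}{\sqrt{m}}-\frac{N_1}{\sqrt{N}} \Big) \geq 6\lambda \frac{N_1}{\sqrt{N}} \geq 2e.
$$
If $N_1>m/4$, then, since $N_1 \leq N/2$,
$$
\varphi(N)-\varphi(N_1)-\varphi(N_2) \geq 6\lambda \Big( \sqrt{N_1}-\frac{N_1}{\sqrt{N}} \Big) \geq 6(\sqrt{2}-1)\lambda \frac{N_1}{\sqrt{N}} \geq 2e.
$$
The claim follows.

Coning off the boundary loops of~$W$ gives a closed surface with at most $4|W|$ triangles. Restrict its division to~$W$. Each separating edge contributes two sides, so
$$
\sum_i |\partial W_i| \leq |\partial W|+2\varphi(4|W|) \leq |\partial W|+96\lambda \, |W|/\sqrt{m}.
$$
It remains to multiply by~$\eta$.
\end{proof}

We will also need domains of small diameter. We obtain them by growing balls, as in~\cite{LR}, under a regularity assumption of the type used in~\cite{Gr83}.

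\begin{definition}
A closed $\eta$-surface is \emph{regular} if every set~$W$ of triangles lying in a ball of radius~$2$ satisfies $\length(\partial W) \geq \frac{1}{3}\sqrt{\area(W)}$. Equivalently, $|\partial W| \geq \frac{1}{3}\sqrt{|W|}$.
\end{definition}

\begin{lemma} \label{lem:grow}
Let $0<\eps \leq 1$ and $b \geq 1$. In a regular $\eta$-surface, every set~$Q$ of triangles of area at most~$b$ has a partition into sets~$W_i$ of diameter at most $10 \, \eps^{-1} \log(3600 \, b)$ such that
$$
\sum_i \length(\partial W_i) \leq 3 \, \length(\partial Q)+4\eps \, \area(Q).
$$
\end{lemma}

\begin{proof}
Fix a triangle of~$Q$. Let $B_j$ be the set of triangles which can be reached from it within~$Q$ by crossing at most $j$ edges. This set lies in a ball of radius $(j+1)\eta$. Let $n_j=|B_j|$, and let $e_j$ be the number of edges between $B_j$ and $Q \setminus B_j$. Then $n_{j+1}-n_j \geq e_j/3$. Let $J$ be the first index such that
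\begin{equation} \label{eq:stop}
\eta \, e_J \leq \eps \, \area(B_J) \quad \text{ or } \quad e_J \leq \tfrac{1}{3} |\partial B_J|.
\end{equation}

For $j<J$ and $j \leq 1/\eta$, regularity gives $n_{j+1}-n_j \geq \sqrt{n_j}/27$. Hence $\sqrt{n_{j+1}} \geq \sqrt{n_j}+1/60$. So, unless the process has stopped, the area of~$B_j$ reaches $1/3600$ after $\lfloor 1/\eta \rfloor+1$ steps. Furthermore, $n_{j+1} \geq (1+\eps\eta/3) \, n_j$ for every $j<J$. As $\area(B_J) \leq b$, there are at most $4(\eps\eta)^{-1}\log(3600 \, b)$ further steps. The diameter of $W=B_J$ is therefore at most
$$
2(J+1)\eta \leq 6+8\eps^{-1}\log(3600 \, b) \leq 10 \, \eps^{-1}\log(3600 \, b).
$$

Write $|\partial W|=e_J+e'$, where $e'$ counts the sides of~$\partial W$ lying in~$\partial Q$. Then $|\partial (Q \setminus W)|=|\partial Q|+e_J-e'$. Thus
$$
\length(\partial W)+3 \, \length(\partial (Q \setminus W))-3 \, \length(\partial Q)=\eta \, (4e_J-2e').
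$$
In both cases of~\eqref{eq:stop}, the right-hand side is at most $4\eps \, \area(W)$. We conclude by induction, applied to $Q \setminus W$.
\end{proof}

\begin{corollary} \label{coro:div}
For every $0<\eps \leq 1$, there is a constant~$C_\eps$ with the following property. Let $S$ be a regular $\eta$-surface of genus at most~$g$ and area at most~$A$, and let
$$
R=C_\eps \log(3+\min\{g,A\}) \geq 1.
$$
Then every set~$F$ of triangles of~$S$ has a partition into sets~$W_i$ of diameter at most~$R$ such that
$$
\sum_i \length(\partial W_i) \leq 3 \, \length(\partial F)+7\eps \, \area(F).
$$
\end{corollary}

\begin{proof}
Let $b=\min\{A+1, \, C_0^2(g+1)/\eps^2\}$. If $b=A+1$, apply Lemma~\ref{lem:grow} to~$F$. Otherwise, Proposition~\ref{prop:div} divides~$F$ into sets of area at most~$b$ whose total boundary length is at most $\length(\partial F)+\eps \, \area(F)$. Apply Lemma~\ref{lem:grow} to each of them.
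\end{proof}

Partitions of graphs of genus~$g$ with a similar logarithmic loss were obtained by other means in~\cite{LeS}.

\section{Area of projected loops} \label{sec:loops}

We first translate Proposition~\ref{prop:thin} in terms of area.

\begin{lemma} \label{lem:small}
For every $\eps>0$, there exist $s_1$ and $\kappa$ such that the following holds for all $s \geq s_1$, $r \geq 0$ and $\eta \leq 1$. If $\gamma$ is an $\eta$-loop of length at most~$s$ lying above level $r+\kappa s$, then $\pi_r\gamma$ spans an $\eta$-disk of area at most~$\eps s^2$.
\end{lemma}

\begin{proof}
Choose an integer $n \geq \max\{2,656/\eps\}$ and set $\delta=1/n^2$. Let $s_0$ and~$\kappa$ be given by Proposition~\ref{prop:thin}, and let $s_1=\max\{s_0,n^2\}$. Thus $\eta \leq \delta s$.

Divide $\pi_r\gamma$ into at most $n$ arcs of length at most $2s/n$. Join a fixed vertex~$y_0$ of~$\pi_r\gamma$ to each division point by an $\eta$-path running along the geodesic, with vertices at distance $0,\eta,2\eta,\dots$ from~$y_0$. It is enough to fill each of the resulting sectors with area at most $656 \, s^2/n^2$.

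Consider a sector whose arc has endpoints $y_1$ and~$y_2$, and let $t \leq s$ be as in Proposition~\ref{prop:thin}. Beyond distance~$t$ from~$y_0$, each of its two geodesic sides has length at most $d(y_1,y_2) \leq 2s/n$. Let $h$ be a multiple of~$\eta$ between $\delta s$ and $2\delta s$. For each positive multiple $u \leq t$ of~$h$, join the points of the two sides at distance~$u$ from~$y_0$ by an $\eta$-path of length at most~$2\delta s$.

These paths cut the sector into at most $1/\delta$ cells of perimeter at most~$8\delta s$, and one last cell of perimeter at most $8\delta s+6s/n \leq 10s/n$. By Lemma~\ref{lem:disk}, the cells can be filled with total area at most $4(64 \, \delta s^2+100 \, s^2/n^2)=656 \, s^2/n^2$.
\end{proof}

The division of Section~\ref{sec:cut} turns this subquadratic bound into a linear one. The point of the next statement is that the area bound does not depend on~$R$.

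\begin{proposition} \label{prop:loop}
There exists $C_1=C_1(X) \geq 1$ such that the following holds for all $\eta \leq 1 \leq R$ and $r \geq 0$. If $\gamma$ is an $\eta$-loop of diameter at most~$R$ lying above level $r+C_1R$, then $\pi_r\gamma$ spans an $\eta$-disk of area at most $C_1 \, \length(\gamma)$.
\end{proposition}

\begin{proof}
Fix $\eps=(4C_0)^{-4}$, and let $s_1$ and $\kappa$ be as in Lemma~\ref{lem:small}. Take $s \geq s_1$ so large that $b:=\sqrt{\eps} \, s^2 \geq C_0^2$. Put $L=\kappa s$ and $\theta=\sqrt{\eps} \, s$.

Let $\rho \geq 0$, and let $D$ be an $\eta$-disk above level $\rho+L$. We claim that $\pi_\rho \partial D$ spans an $\eta$-disk~$D'$ above level $\rho-s$ with
\begin{equation} \label{eq:half}
\area(D') \leq \tfrac{1}{2} \, \area(D)+2s \, \length(\partial D).
\end{equation}

Divide $D$ into sets~$W_i$ of area at most~$b$ by Proposition~\ref{prop:div}, with $g=0$, and apply~$\pi_\rho$. If $\length(\partial W_i) \geq s$, we keep~$\pi_\rho W_i$. Its area is at most $b=\theta s \leq \theta \, \length(\partial W_i)$.

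Otherwise, let $\omega$ be a boundary loop of~$W_i$. By Lemmas~\ref{lem:disk} and~\ref{lem:small}, the loop $\pi_\rho \omega$ spans an $\eta$-disk of area at most
$$
\min\{4 \, \length(\omega)^2, \, \eps s^2\} \leq 2\theta \, \length(\omega).
$$
We move this disk into the ball of radius~$s$ around a vertex of~$\pi_\rho \omega$, so that it lies above level $\rho-s$. We replace $\pi_\rho W_i$ with these disks.

Let $D'$ be the component of the resulting surface which contains the boundary. It is a disk, and
$$
\area(D') \leq 2\theta \sum_i \length(\partial W_i) \leq 2\theta \, \length(\partial D)+\frac{2\theta C_0}{\sqrt{b}} \, \area(D).
$$
As $\theta \leq s$ and $2\theta C_0/\sqrt{b}=2C_0 \, \eps^{1/4}=\frac{1}{2}$, this proves~\eqref{eq:half}.

Now set $C_1=1+4(L+s)$, and let $\gamma$ be as in the statement, of length~$\ell$. By Lemma~\ref{lem:disk}, it spans an $\eta$-disk of area at most $8R\ell$ above level $r+4(L+s)R$. Let $q=\lceil \log_2(8R) \rceil$, so that $q \leq 4R$. Apply the claim successively with $\rho=r+(q-j)(L+s)$, for $j=1,\dots,q$. The last disk has boundary~$\pi_r\gamma$, and its area is at most
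$$
2^{-q} \cdot 8R\ell+4s\ell \leq C_1\ell. \qedhere
$$
\end{proof}

\section{Proof of the filling inequality} \label{sec:proof}

By Proposition~\ref{prop:approx}, where we let $\eps$ tend to zero, Theorem~\ref{theo:A} is a consequence of its simplicial version.

\begin{theorem} \label{theo:simp}
There exists $C_2=C_2(X)$ such that, for every $\eta \leq 1$, every closed $\eta$-surface~$S$ of genus at most~$g$ and area at most~$A$ satisfies
$$
\Fill[S] \leq C_2 \, \log(3+\min\{g,A\}) \, \area(S).
$$
\end{theorem}

\begin{proof}
Fix $\eta$, $g$ and~$A$. Let $R$ be given by Corollary~\ref{coro:div} for $\eps=1/(28C_1)$, and set $H=150 \, C_1R$. We will prove that $\Fill[S] \leq 60 \, H \, \area(S)$ by induction on the number of triangles.

Let $S$ be nonempty. It suffices to find a closed $\eta$-surface~$S'$ of genus at most~$g$, possibly empty, with fewer triangles than~$S$ and such that
\begin{equation} \label{eq:step}
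\Fill([S]-[S']) \leq 60 \, H \, \big( \area(S)-\area(S') \big).
\end{equation}

\medskip

{\it First case:} The surface $S$ is not regular. Some nonempty set~$W$ of triangles lies in a ball of radius~$2$ and satisfies $\length(\partial W)^2<\frac{1}{9}\area(W)$. By Lemma~\ref{lem:disk}, its boundary loops span $\eta$-disks in the same ball, of total area at most $\frac{1}{2}\area(W)$. Let $S'$ be obtained by replacing~$W$ with these disks. The area decreases by at least $\frac{1}{2}\area(W)$, and~\eqref{eq:cone} gives
$$
\Fill([S]-[S']) \leq 9 \cdot \tfrac{3}{2} \, \area(W).
$$
Hence~\eqref{eq:step}.

\medskip

{\it Second case:} The surface $S$ is regular. For $t \in \R$, let $F_t$ be the set of triangles with a vertex at distance greater than~$t$ from~$p$, and let $a(t)=\area(F_t)$. The function~$a$ is nonincreasing. It equals $\area(S)$ for $t<0$ and vanishes for large~$t$. So there is a largest integer multiple~$t$ of~$2H$ such that
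\begin{equation} \label{eq:t}
a(t)>0 \quad \text{ and } \quad a(t-2H) \leq 2 \, a(t).
\end{equation}
By maximality, $a(t+2jH) \leq 2^{-j}a(t)$ for every $j \geq 0$.

Set $r=\max\{0,t-2H\}$. Then
$$
\eta \sum_{j \geq 0} a(r+j\eta) \leq \eta \, a(r)+\int_{t-2H}^{\infty} a \leq (2\eta+4H+4H) \, a(t) \leq 9H \, a(t).
$$
From~\eqref{eq:push}, we deduce
\begin{equation} \label{eq:cost1}
\Fill([S]-[\pi_r S]) \leq 27H \, a(t).
\end{equation}
If $r=0$, then $[\pi_rS]=0$ and \eqref{eq:step} holds with $S'$ empty. So we assume that $r=t-2H>0$.

Let us choose where to cut. The interval $]t-H,t]$ contains $\lfloor H/\eta \rfloor \geq H/(2\eta)$ disjoint intervals $]u,u+\eta]$. By~\eqref{eq:t}, one of them satisfies
$$
a(u)-a(u+\eta) \leq 4\eta \, a(t)/H.
$$
Put $F=F_u$, so that $\area(F) \geq a(t)$. A triangle of~$F$ with a side in~$\partial F$ has two vertices in~$B(p,u)$, and therefore does not belong to~$F_{u+\eta}$. It follows that
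\begin{equation} \label{eq:bdry}
\length(\partial F) \leq \frac{3}{\eta} \big( a(u)-a(u+\eta) \big) \leq \frac{12}{H} \, \area(F).
\end{equation}
Moreover, $F$ lies above level $u-\eta \geq r+H-1 \geq r+C_1R$.

Divide $F$ into sets~$W_i$ of diameter at most~$R$ as in Corollary~\ref{coro:div}. Proposition~\ref{prop:loop} applies to each of their boundary loops. The projections of these loops under~$\pi_r$ thus span $\eta$-disks whose total area is at most
$$
C_1 \big( 3 \, \length(\partial F)+7\eps \, \area(F) \big) \leq \Big( \frac{36 \, C_1}{H}+\frac{1}{4} \Big) \area(F) \leq \frac{1}{2} \, \area(F),
$$
by~\eqref{eq:bdry}. We move the disks associated to~$W_i$ into a ball of radius~$R$ containing~$\pi_rW_i$.

Let $S'$ be obtained from~$\pi_rS$ by replacing every $\pi_rW_i$ with its disks. This closed $\eta$-surface has genus at most~$g$, and
\begin{equation} \label{eq:gain}
\area(S)-\area(S') \geq \tfrac{1}{2} \, \area(F)>0.
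\end{equation}
The difference $[\pi_rS]-[S']$ is a sum of cycles, one for each~$W_i$. Each of them lies in a ball of radius~$R$, and together they have at most $\frac{3}{2}|F|$ triangles. By~\eqref{eq:cone},
\begin{equation} \label{eq:cost2}
\Fill([\pi_rS]-[S']) \leq 6R \cdot \tfrac{3}{2} \, \area(F).
\end{equation}
Adding \eqref{eq:cost1} and~\eqref{eq:cost2}, we obtain
$$
\Fill([S]-[S']) \leq (27H+9R) \, \area(F) \leq 30H \, \area(F).
$$
Together with~\eqref{eq:gain}, this gives~\eqref{eq:step}.
\end{proof}

\begin{remark}
The constant of Theorem~\ref{theo:A} depends on~$X$ only through the values of $s_0$ and~$\kappa$ in Proposition~\ref{prop:thin}, for one universal value of~$\delta$.
\end{remark}

\section{Optimality of the logarithmic factor} \label{sec:opt}

The example is made of cones over surfaces with large systole, similar to the cones used in geometric small cancellation theory.

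By~\cite{BuS}, there exist closed oriented hyperbolic surfaces $(\Sigma_j,G_j)$ of genus $g_j \to \infty$ whose systole is at least a positive constant times $\log g_j$. Denote this systole by $2\pi\rho_j$. Let $X_j$ be the cone over~$\Sigma_j$ with the metric
$$
dr^2+(r/\rho_j)^2 \, G_j, \qquad 0 \leq r \leq \rho_j.
$$
The surface $(\Sigma_j,\rho_j^{-2}G_j)$ is compact, negatively curved, and has no closed geodesic shorter than~$2\pi$. It is therefore $\CAT(1)$, and its Euclidean cone is $\CAT(0)$, \cf~\cite[II.4.16 and II.3.14]{BH}. The space~$X_j$ is a ball in this cone, so it is $\CAT(0)$ too.

Define $X$ by attaching the tip of each~$X_j$ to the point~$j$ of a half-line. This is a proper $\CAT(0)$ space, \cf~\cite[II.11.1]{BH}. Let $f_j:\Sigma_j \to X$ be the inclusion at $r=\rho_j$. Its area is $4\pi(g_j-1)$.

\begin{lemma} \label{lem:rank}
The space $X$ has asymptotic rank two.
\end{lemma}

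\begin{proof}
The cones over geodesic arcs are arbitrarily large flat sectors, so the rank is at least two. If it were larger, some asymptotic cone, with scales $s_n \to \infty$, would contain a Euclidean three-ball~$B$.

This ball does not lie in the limit of the half-line. Hence there are $\mu>0$ and an interior point $x=(x_n)$ of~$B$ such that $x_n$ lies in some~$X_j$, with $j=j(n)$, at distance $r_n \geq 100\mu s_n$ from the tip. On the ball $B(x_n,\mu s_n)$, we have $|r-r_n| \leq r_n/100$, and the angle with~$x_n$ at the tip is at most~$1/50$. The injectivity radius of the angular metric is~$\pi$. So this ball is $2$-bilipschitz to a subset of the product of~$\R$ with a hyperbolic plane whose distances are multiplied by $r_n/\rho_j \leq 1$.

After division by~$s_n$, these planes converge to an $\R$-tree~$T$. Thus a neighborhood of~$x$ in~$B$ embeds into $\R \times T$. This is impossible, since the compact subsets of $\R \times T$ have topological dimension at most two.
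\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
Collapsing the complement of~$X_j$ to the tip is a $1$-Lipschitz retraction. So we need only consider fillings of~$f_j$ lying in~$X_j$. Such a filling represents the generator of $H_3(X_j,\partial X_j) \simeq \Z$, as does the cone itself. It has local degree one at every point with $0<r<\rho_j$, and hence covers all these points. Therefore,
$$
\FV(f_j) \geq \vol(X_j)=\frac{\rho_j}{3} \, \area(f_j) \geq c \, \area(f_j) \, \log g_j.
$$
With Lemma~\ref{lem:rank}, this proves the theorem.
\end{proof}

\begin{remark}
By the constancy theorem, the same lower bound holds for fillings by integral currents. The space~$X$ therefore also disproves the formulation of the conjecture in terms of currents.
\end{remark}

\end{document}
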